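\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newcommand{\BV}{\mathbb V}
\newcommand{\BF}{\mathbb F}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CA}{\mathcal A}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\CI}{\mathcal I}
\newcommand{\CL}{\mathcal L}
\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}
\newcommand{\CT}{\mathcal T}
\newcommand{\CV}{\mathcal V}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\FS}{\mathfrak S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fq}{\mathfrak q}
\newcommand{\bh}{\mathbf h}
\newcommand{\one}{\mathbf 1}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\Lt}{\otimes^{\mathbb L}}
\newcommand{\del}{\operatorname{\partial Orb}}
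\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\len}{len}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{A local proof of the Arithmetic Fundamental Lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a purely local proof of the arithmetic fundamental lemma over every $p$-adic field with $p$ odd. The earlier proofs rest on the modularity of generating series of divisors on Shimura varieties. We replace this by an explicit formula for the Fourier transform of the intersection number in its vector variable. The main step is to find the length of a Kudla--Rapoport divisor at a point with complex multiplication by an arbitrary order, which we do by a computation with power series in one variable.
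\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
Fix an odd prime $p$, a finite extension $F_0$ of $\BQ_p$ with residue cardinality $q$, and the unramified quadratic extension $F/F_0$. W.~Zhang \cite{Z12} conjectured the arithmetic fundamental lemma (AFL) as a local input for his approach to the arithmetic Gan--Gross--Prasad conjecture. In the semi-Lie form of \cite{Z19}, it compares two numbers.
\begin{enumerate}
\item The central derivative $\del(\gamma,u')$ of a $\mathrm{GL}_n(F_0)$-orbital integral of the characteristic function of $(S_n\times V_n')(O_{F_0})$. Here $S_n=\{\gamma\in\operatorname{Res}_{F/F_0}\mathrm{GL}_n\mid\gamma\ov\gamma=1\}$ and $V'_n=F_0^n\times(F_0^n)^*$.
\item The intersection number $\Int(g,u)$, on a unitary Rapoport--Zink (RZ) space $\CN_n$, of the derived fixed point locus of $g$ with the Kudla--Rapoport (KR) divisor of $u$. Here $u$ lies in the non-split hermitian space $\BV_n$ of dimension $n$, and $g\in\mathrm U(\BV_n)$.
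\end{enumerate}
The definitions are recalled in \S\ref{ss:RZ} and \S\ref{ss:count}. We give a new proof of the following theorem.

\begin{theorem}\label{thm:AFL}
Let $n\geq1$. If the regular semisimple elements $(\gamma,u')\in(S_n\times V'_n)(F_0)$ and $(g,u)\in \mathrm U(\BV_n)\times\BV_n$ match, then
\[
\del(\gamma,u')=-\Int(g,u)\log q.
\]
\end{theorem}

This was proved by W.~Zhang \cite{Z19} for $F_0=\BQ_p$ and $p\geq n$, by Mihatsch--Zhang \cite[Thm.~10.1]{MZ} for $q\geq n$, and by Z.~Zhang \cite{ZZ} for all odd $q$. All three proofs are global. They use integral models of Shimura varieties, their uniformization, two kinds of Green functions, the modularity of generating series of divisors, smooth transfer, and the Jacquet--Rallis fundamental lemma. To our knowledge, local proofs existed only in special cases, such as low rank \cite{Z12} and the minuscule case \cite{RTZ}.

Our proof uses none of these tools, and it reproves the Jacquet--Rallis fundamental lemma on the way. Apart from textbook material, it takes for granted four standard facts about $\CN_n$, listed in \S\ref{ss:RZ}, and the classification of formal modules by Breuil windows (Thm.~\ref{thm:windows}).

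\subsection{Outline of the proof}
Fix $g$ with distinct eigenvalues, and view both sides of the AFL as functions of $u$. By induction on $n$, their difference vanishes wherever $\pair{u,u}$ has valuation $\leq0$. By an uncertainty principle, the difference is zero as soon as it is an eigenfunction of the Fourier transform. This is the scheme of Beuzart-Plessis' proof of the fundamental lemma \cite{BP} and of Li--Zhang's proof of the Kudla--Rapoport conjecture \cite{LZ}. The use of the Weil representation in this context goes back to \cite{Z14,Z19}.

The obstacle is that $\Int(g,\cdot)$ is not itself an eigenfunction. We compute the defect. Let $E_0=\prod k$ be the algebra of self-adjoint elements of $F[g]$, and let $\fq(u)\in E_0$ be the invariant of the orbit of $(g,u)$. Then
\begin{equation}\label{eq:intro}
\Int(g,u)+\wh{\Int(g,\cdot)}(u)=\sum_k d_k\int_{k^\times}I\big(\fq(u)+t\big)\,d^\times t,
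\end{equation}
where $d_k$ is the residue degree of $k/F_0$ and $I$ is the \emph{unitary} orbital integral of the ordinary fundamental lemma. The analytic side satisfies the same equation, as one sees by differentiating a functional equation (Part~3).

As in \cite{LZ}, we split the fixed point locus into a vertical and a horizontal part. The vertical part contributes nothing to the left side of \eqref{eq:intro}. This is a theorem of Li--Zhang, who deduce it from the Tate conjecture for certain Deligne--Lusztig varieties. Part~1 contains a short direct proof.

The horizontal part consists of CM points, and its treatment in Part~2 is the main new step. The length of the KR divisor at such a point is a sum of characteristic functions of integral lattices, evaluated at $u$. A limit in the style of Tate's canonical height completes this sum by adding duals of integral lattices. The completed function obeys a distribution relation under isogenies, like the valuation on a one-dimensional formal group \cite{Lub}. It can therefore be computed from the case of a maximal order, which extends Gross' formula for canonical liftings \cite{Gr}. The answer, an integral reminiscent of Q.~Li's formula on Lubin--Tate spaces \cite{Li}, equals its own Fourier transform. It follows that the added terms are the Fourier transform of the original ones.

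Two auxiliary steps are known and are included with proofs: the lattice count in \S\ref{ss:count}, from \cite{RTZ}, and the induction step in \S\ref{ss:ind}, which uses the relative Cayley map of \cite{ZZ}.

\subsection{Notation}
\begin{itemize}
\item $\varpi$ is a uniformizer of $F_0$, and $\breve F$ is the completed maximal unramified extension of $F$. It has ring of integers $\breve O$, residue field $\BF$, and Frobenius $\sigma$ over $F_0$.
\item A lattice $L$ in an $F/F_0$-hermitian space $V$ is an $O_F$-lattice of full rank. It is \emph{integral} if $L\subseteq L^\vee$, and a \emph{vertex lattice} if moreover $\varpi L^\vee\subseteq L$. We put $\varepsilon_V=1$ if $V$ contains a self-dual lattice, and $\varepsilon_V=-1$ otherwise. For an $O_F$-algebra $A$ we write $L_A=L\otimes_{O_F}A$ and $V_A=V\otimes_{O_F}A$.
\item A pair $(g,u)\in\mathrm U(V)\times V$ is \emph{regular semisimple} if the $g^iu$ span $V$.
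\item $\psi$ is a character of $F_0$ with conductor $O_{F_0}$. The Fourier transform on $V$ has kernel $\psi(\tr_{F/F_0}\pair{u,y})$ and uses the self-dual measure, so that $\wh{\one_L}=\vol(L)\one_{L^\vee}$. Locally integrable functions are transformed as distributions, and identities between them hold almost everywhere.
\end{itemize}

\part{KR divisors on curves}

\section{RZ spaces and Breuil windows}

\subsection{Unitary RZ spaces}\label{ss:RZ}
We use the definitions of \cite[\S9]{MZ}. The formal scheme $\CN=\CN_n$ over $\Spf\breve O$ classifies strict formal $O_{F_0}$-modules $X$ of relative height $2n$, with an $O_F$-action of signature $(n-1,1)$, a compatible principal polarization, and a framing by a fixed supersingular object $\mathbb X$ over $\BF$. Let $\CE$ be the canonical lift of the object $\mathbb E$ of signature $(1,0)$. The space $\BV=\BV_n=\Hom^\circ_{O_F}(\mathbb E,\mathbb X)$ carries the hermitian form $\pair{u,u'}=u'^*\circ u$, and $\varepsilon_\BV=-1$. The group $\mathrm U(\BV)$ acts on $\CN$ through the framing.

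The KR divisor $\CZ(u)$ is the locus where $u$ lifts to a homomorphism $\CE\to X$. Note that $\CZ(u)\cap\CZ(u')$ is empty unless $\pair{u,u'}\in O_F$. Let $\Gr(g)$ and $\Delta$ be the graph of $g$ and the diagonal in $\CN\times\CN$, and put $\CN^g=\Gr(g)\cap\Delta$. For a coherent sheaf or complex $\CG$ on $\CN$, set
\[
\Int_\CG(u)=\chi\big(\CN,\CO_{\CZ(u)}\Lt\CG\big).
\]
Then $\Int(g,u)$ is $\Int_\CG(u)$ for $\CG=\CO_{\Gr(g)}\Lt_{\CO_{\CN\times\CN}}\CO_\Delta$. We use the following facts.
\begin{enumerate}
\item[(N1)] $\CN$ is formally smooth of relative dimension $n-1$, and $\CZ(u)$ is a Cartier divisor for $u\ne0$. If $\pair{u,u}=1$, then splitting off $\CE$ identifies $\CZ(u)$ with $\CN_{n-1}$ and $u^\perp$ with $\BV_{n-1}$, compatibly with KR divisors and group actions \cite{KR}.
\item[(N2)] Let $\Lambda\subset\BV$ be a vertex lattice with $\len(\Lambda^\vee/\Lambda)=2d+1$. The reduced scheme $\CV(\Lambda)$ of $\bigcap_{u\in\Lambda}\CZ(u)$ is a smooth projective variety of dimension $d$. Every irreducible component of $\CN_{\rm red}$ has this form \cite{VW,KR}; see \cite[\S2]{LZ} for general $F_0$.
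\item[(N3)] $\Lie X$ is the quotient of a vector bundle $D(X)$ of rank $2n$ by the Hodge filtration. The bundle $D(X)$ extends functorially to square-zero thickenings. Deformations correspond to lifts of the Hodge filtration, and a homomorphism deforms if and only if it respects the lifts (Grothendieck--Messing theory, \cite{ACZ}).
\item[(N4)] For regular semisimple $(g,u)$, the intersection $\CZ(u)\cap\CN^g$ is a proper scheme over $\Spf\breve O$, and $\Int(g,u)$ is locally constant in $(g,u)$ \cite[\S4, Thm.~4.1]{M-LC}.
\end{enumerate}
Let $S\subseteq\CN_{\rm red}$ be an irreducible closed subvariety. Then $\Lambda(S)=\{u\mid S\subseteq\CZ(u)\}$ is integral, and contains a vertex lattice by (N2). Hence it is a vertex lattice.

\subsection{Points over discrete valuation rings}
Let $R$ be $\BF[[x]]$, or the ring of integers of a finite extension of $\breve F$. Write $R=\FS/\xi$, where $\FS=\breve O[[x]]$, the variable $x$ maps to a uniformizer, and $\xi(0)=\varpi$. Extend $\sigma$ to an endomorphism $\varphi$ of $\breve F((x))$ by $\varphi(x)=x^q$.

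\begin{theorem}[\cite{ACZ,Lau,Ch}]\label{thm:windows}
Let $1\leq t\leq\infty$, with $x^\infty=0$. Formal $\varpi$-divisible strict $O_{F_0}$-modules $X$ over $R/x^t$ are equivalent to pairs $(P,\phi)$ of the following kind: $P$ is a finite free $\FS/x^t$-module, and $\phi\colon P\to\varphi^*P$ is a linear map, nilpotent modulo $(\varpi,x)$, whose cokernel is a free $R/x^t$-module. The equivalence is compatible with lowering $t$ and with duality, where $(P,\phi)^\vee=(P^*,(\xi\phi^{-1})^*)$. It identifies $D(X)\to\Lie X$ with $\varphi^*P/\xi\to\operatorname{coker}\phi$.
\end{theorem}

Here \cite{ACZ} passes from formal modules to displays; see \cite{M-Th} for duals and polarizations. The passage from displays to pairs is \cite[\S\S7--8]{Lau} for $F_0=\BQ_p$, and \cite{Ch} in general. It is usually quoted for $t=\infty$, but it is proved by induction on $t$: on both sides, lifts from $t$ to $t+1$ correspond to lifts of the Hodge filtration.

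Put $\BV[[x]]=\BV\otimes_F\breve F[[x]]$ and $\BV((x))=\BV[[x]][1/x]$. In all such tensor products, $F$ maps to $\breve F$ by the \emph{conjugate} of the structure map. Define
\[
\tau=1\otimes\varphi^2,\qquad \{u\otimes a,u'\otimes a'\}=\pair{u,u'}\,a\,\varphi(a').
\]
We also write $\tau=\varphi^2$ on scalars. One has
\begin{equation}\label{eq:sym}
\{\tau y',y\}=\varphi\{y,y'\}.
\end{equation}
An \emph{$\FS$-lattice} $M$ is the $\FS$-span of an $\breve F[[x]]$-basis of $\BV[[x]]$. Its dual is $M^\vee=\{y\mid\{y,M\}\subseteq\FS\}$, and $\ov M=M/xM$ is an $\breve O$-lattice in $\BV_{\breve F}$. For $z\in\BV((x))$, put
\[
v_M(z)=\sup\big\{t\in\BZ\ \big|\ z\in M[1/x]+x^t\BV[[x]]\big\}.
\]
Thus $v_M(z)$ is the first power of $x$ at which the coordinates of $z$ in a basis of $M$ have a non-integral coefficient. It satisfies the ultrametric inequality. If $M\subseteq M'$ are $\FS$-lattices, then $x$ is a non-zero-divisor on $M'/M$, with quotient $\ov M{}'/\ov M$. Moreover $M'\cap x^t\BV[[x]]=x^tM'$, so
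\begin{equation}\label{eq:ord}
\text{for $z\in M'[1/x]$, the number $v_M(z)$ is the $x$-adic order of $z$ in $(M'/M)[1/x]$.}
\end{equation}

\begin{proposition}\label{prop:points}
There is a $\mathrm U(\BV)$-equivariant bijection between $\CN(R)=\Hom(\Spf R,\CN)$ and the set of $\FS$-lattices $M$ with $M\subset M^\vee$ and $M^\vee/M\cong R$. The pullback of $\CZ(u)$ to the point $M$ has length $v_M(u)$.
\end{proposition}

\begin{proof}
Let $(P,\phi)$ and $(P',\phi')$ belong to $X$ and $\CE$. Write $P=P_0\oplus P_1$, where $O_F$ acts on $P_0$ by the structure map and on $P_1$ by its conjugate, and likewise for $P'$. Then $\phi$ maps $P_i$ to $\varphi^*P_{1-i}$, the polarization puts $P_0$ and $P_1$ in perfect duality, and $\phi'\colon P'_1\to\varphi^*P'_0$ is bijective.

Over $\breve F[[x]]$, the maps $\phi$ and $\phi'$ are invertible. Since $\varphi(x^t)\in(x^{t+1})$, a homomorphism of such pairs over $\breve F[[x]]/x^t$ lifts uniquely to $\breve F[[x]]$. So the identification given by the framing modulo $x$ extends to
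\[
P\otimes_\FS\breve F[[x]]=\BV\otimes_{O_F}P'\otimes_\FS\breve F[[x]],
\]
compatibly with all structures. A point of $\CN(R)$ is therefore a self-dual $O_F$-stable $\FS$-lattice $P$ in the right side, such that $\phi$ maps $P_1$ into $\varphi^*P_0$ with cokernel $R$, and $P_0$ into $\varphi^*P_1$ with cokernel $R^{n-1}$. Nilpotence is automatic, as $\mathbb X$ is supersingular. Write $P_1=M\otimes P_1'$. Self-duality determines $P_0$ from $M$, and gives $\varphi^*P_0=M^\vee\otimes\varphi^*P'_0$. The first cokernel condition is thus the one in the statement. The second follows from it by duality.

The vector $u$ is a homomorphism over $R/x^t$ if and only if $p'\mapsto u\otimes p'$ is integral modulo $x^t$. On $P'_1$ this says $v_M(u)\geq t$. On $P_0'$ it says $\{M,u\}\subseteq\FS+x^t\breve F[[x]]$, which follows from $v_M(u)\geq t$ because $\{M,M\}\subseteq\FS$.
\end{proof}

Let $D(X)_1$ and $\CL$ be the summands of $D(X)$ and $\Lie X$ on which $O_F$ acts by the conjugate map. Then $\CL$ is a line bundle on $\CN$. The proof shows that, up to a twist by the trivial line $D(\CE)_1$,
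\begin{equation}\label{eq:hodge}
\big[D(X)_1\to\CL\big]=\big[M^\vee/\xi M^\vee\to M^\vee/M\big].
\end{equation}

\section{Vertical cycles}

The next statement is contained in \cite[Thm.~6.4.9]{LZ}. Our proof replaces the cohomology of Deligne--Lusztig varieties by a recursion along a flag, which will reappear in Lem.~\ref{lem:tel}. The flag is a version in families of the lattice chain in \cite{Vo}.

\begin{proposition}\label{prop:vert}
Let $\CG$ be a coherent sheaf on some $\CV(\Lambda)$. Then $\Int_\CG$ extends to a Schwartz function on $\BV$, and $\wh{\Int_\CG}=-\Int_\CG$.
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to curves.} Let $\CI$ be the ideal of $\CZ(u)$. By (N3), the obstruction to lifting $u$ modulo $\CI^2$ is a section of $\CL$ with zero locus $\CZ(u)$. It generates $\CL\otimes\CI/\CI^2$, so the normal bundle of $\CZ(u)$ is $\CL$ (cf.~\cite{Ho}). The Chern classes $c_u$ of $\CO(\CZ(u))$ and $\ell$ of $\CL$ on $\CV(\Lambda)$ therefore satisfy $c_u^2=c_u\ell$. By Riemann--Roch,
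\[
\Int_\CG(u)=\deg\big(c_u\cdot(1-\ell/2!+\ell^2/3!-\cdots)\operatorname{ch}(\CG)\operatorname{td}(\CV(\Lambda))\big).
\]
It thus suffices to treat $\Phi(u)=\deg(c_u|_C)$, where $C$ is the normalization of an irreducible curve $S\subseteq\CV(\Lambda)$. We may take $\Lambda=\Lambda(S)$.

\emph{Step 2: a flag.} Let $W=\Lambda^\vee/\Lambda$, a hermitian space over $\BF_{q^2}$ of dimension $2d+1\geq3$. The bundle $W_C=W\otimes\CO_C$ carries $\tau$ and the form induced by $\varpi\{\ ,\ \}$. For a subbundle $U$, let $U^\perp$ be its left orthogonal, and $\tau U$ the subbundle spanned by its image. By \eqref{eq:sym}, $U^{\perp\perp}=\tau U$.

The adjoints of the elements of $\Lambda$ define a map $D(X)_1\to(\Lambda^\vee/\varpi\Lambda^\vee)\otimes\CO_C\to W_C$. Let $U$ be the image of the Hodge filtration. The completion of $C$ at a closed point gives $M\in\CN(\BF[[x]])$ with $\Lambda_\FS\subseteq M\subset M^\vee\subseteq\Lambda^\vee_\FS$, and by \eqref{eq:hodge} the completion of $U$ is $M/\Lambda_\FS$. So $U$ is a subbundle of rank $d$, with $U\subset U^\perp$ and $U^\perp/U\cong\CL$. It contains no non-zero vector of $W$, by the choice of $\Lambda$.

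Put $U_d=U$ and $U_{d+1}=U^\perp$; the latter contains $\tau U$ by \eqref{eq:sym}. For $j>d$, let $U_{j+1}$ be the saturation of $U_j+\tau U_j$. The rank grows by at most one at each step, since $\tau U_{j-1}\subset U_j$. It does grow unless $U_j=W_C$. Otherwise $U_j$ would come from a proper subspace of $W$, whose orthogonal would lie in $U^{\perp\perp}=\tau U$, hence in $U$.

Replacing $C$ by a Frobenius cover only rescales $\Phi$, so we may assume that these subbundles lie in the image of $\tau^d$. With $j'=2d+1-j$, define the lower half of the flag by
\begin{equation}\label{eq:flag}
U_{j'}=\tau^{d-j}U_j^\perp.
\end{equation}
We obtain a full flag $0=U_0\subset\dots\subset U_{2d+1}=W_C$ with $\tau U_j\subset U_{j+1}$, and \eqref{eq:flag} holds for all $j$. Put $\CL_j=U_{j+1}/U_j$. For $1\leq j\leq2d$, let $H_j$ be the divisor on which $\tau U_j=U_j$. It is the zero locus of $\tau\colon\CL_{j-1}^{\otimes q^2}\to\CL_j$.

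\emph{Step 3: the recursion.} For $0\ne u\in W$ and $c\in C(\BF)$, let $v_{j,c}(u)$ be the order of vanishing at $c$ of $u$ as a section of $W_C/U_j$. We claim that
\begin{equation}\label{eq:rec}
v_{j,c}(u)=q^2v_{j-1,c}(u)+H_j(c)\,\one_{U_j(c)}(u).
\end{equation}
Let $t=v_{j,c}(u)$. If $t=0$, all terms vanish. Otherwise write $u=y+r$ near $c$, where $y\in U_j$ and $r$ vanishes to order $t$ (with $r=0$ if $t=\infty$). Let $s$ be the order of $y$ in $\CL_{j-1}$. Since $u=\tau y+\tau r$ and $\tau r$ vanishes to order $q^2t$, we get $t=q^2s+H_j(c)$. So $s<t$ or $r=0$, and in both cases $v_{j-1,c}(u)=s$. This proves \eqref{eq:rec}.

Define functions on $W$ by
\[
\Phi_j(u)=\sum_cv_{j,c}(u)\quad(u\ne0),\qquad\Phi_j(0)=\deg\CL_j,\qquad e_j=q^{-2j}\sum_cH_j(c)\one_{U_j(c)\cap W},
\]
and view them as functions on $\BV$ supported on $\Lambda^\vee$. Then $\Phi=\Phi_d$, by Prop.~\ref{prop:points} for $u\notin\Lambda$ and by Step 1 for $u\in\Lambda$. By \eqref{eq:rec}, and by the definition of $H_j$ at $u=0$, we have $\Phi_j=q^2\Phi_{j-1}+q^{2j}e_j$. Hence
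\begin{equation}\label{eq:two}
q^{-2d}\Phi=\Phi_0+\sum_{j=1}^de_j=q^{-4d}\Phi_{2d}-\sum_{j=d+1}^{2d}e_j.
\end{equation}
Here $\Phi_0=\deg\CL_0\cdot\one_\Lambda$ and $\Phi_{2d}=\deg\CL_{2d}\cdot\one_{\Lambda^\vee}$. The operation $\perp$ involves one Frobenius twist by $q$. So \eqref{eq:flag} gives $H_{j'}=q^{j'-j}H_j$ and $\deg\CL_{2d}=-q^{2d-1}\deg\CL_0$. A subspace of $W$ of dimension $j$ corresponds to a lattice of volume $q^{j-j'}$. Therefore $\wh{e_j}=e_{j'}$ and $\wh{\Phi_0}=-q^{-4d}\Phi_{2d}$, and \eqref{eq:two} gives $\wh\Phi=-\Phi$.
\end{proof}

\part{Intersection with CM points}

\section{The fixed point locus}

\subsection{Main result}\label{ss:setup}
Let $V$ be a hermitian space of dimension $n$. Let $g\in\mathrm U(V)$ have separable characteristic polynomial with coefficients in $O_F$. Then $V$ is free of rank one over the \'etale algebra $E=F[g]$. The self-adjoint elements of $E$ form a product of fields $E_0=\prod k$, and $E=E_0\otimes F$. (Tensor products with $E_0$, $k$ or $O_{E_0}$ are over $O_{F_0}$.) Fix $N\geq1$ with
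\[
\varpi^NO_E\subseteq O_F[g].
\]
For each factor $k$, let $\pi=\pi_k$ be a uniformizer, $d_k$ the residue degree over $F_0$, and $q_k=q^{d_k}$. We call $k$ \emph{inert} if $k\otimes F$ is a field, which means that $d_k$ is odd, and \emph{split} otherwise.

Define $\fq\colon V\to E_0$ by $\pair{au,u}=\tr_{E_0/F_0}(a\,\fq(u))$ for $a\in E_0$. The pair $(g,u)$ is regular semisimple if and only if $\zeta=\fq(u)$ is invertible. In that case $(V,g,u)$ is isomorphic to $(E,g,1)$ with the form $\tr_{E/F}(\zeta a\ov b)$. So the number
\[
I(g,u)=\#\{\Lambda\subset V\mid\Lambda=\Lambda^\vee=g\Lambda,\ u\in\Lambda\}
\]
depends only on $\zeta$. Letting $V$ vary, we obtain a function $I(\zeta)$ on $E_0^\times$. For a function $h$ on $E_0^\times$, put
\[
\CT h(\zeta)=\sum_kd_k\int_{k^\times}h(\zeta+t)\,d^\times t,\qquad\vol(O_k^\times,d^\times t)=1.
\]

\begin{theorem}\label{thm:geo}
For $V=\BV$, the function $\Int(g,\cdot)$ is locally integrable, and
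\[
\Int(g,\cdot)+\wh{\Int(g,\cdot)}=(\CT I)\circ\fq.
\]
\end{theorem}

Let $\Gamma\subset E^\times$ be generated by the elements $(\pi,\pi^{-1})\in k\times k=k\otimes F$, for $k$ split. It is a subgroup of $\mathrm U(V)$ that commutes with $g$ and acts freely on lattices.

\begin{lemma}\label{lem:fin}
The $g$-stable vertex lattices in $V$ form finitely many $\Gamma$-orbits. For every lattice $L$, the function $\sum_{\gamma\in\Gamma}\one_{\gamma L}$ is locally integrable.
\end{lemma}

\begin{proof}
If $\Lambda$ is $g$-stable, then $\varpi^NO_E\Lambda\subseteq\Lambda\subseteq O_E\Lambda$. If it is also a vertex lattice, then $O_E\Lambda$ is at bounded distance from its dual. The $O_E$-lattices form a torsor under $E^\times/O_E^\times$, and $\Gamma$ is the kernel of $a\mapsto a\ov a$ on this group. This gives the first claim. The second holds because $\vol(L'\cap\gamma L)$ decays exponentially in $\gamma$, for every lattice $L'$.
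\end{proof}

\subsection{Horizontal and vertical parts}
For the rest of Part~2, $V=\BV$. Put $B=\FS[1/\varpi]$. The module $\BV[[x]]$ is free of rank one over $E_0\otimes\breve F[[x]]$. We let $\varphi$ act on this ring through the second factor, so that $\{y,ay'\}=\{\varphi(a)y,y'\}$.

\begin{lemma}\label{lem:gen}
Let $M\in\CN^g(R)$. There is $\theta\in E_0\otimes B$, with $\theta(0)=1$ and $(E_0\otimes B)/\theta\cong R[1/\varpi]$ as $B$-modules, such that
\begin{equation}\label{eq:f}
M[1/\varpi]=f\,\BV_B,\qquad f=\prod_{i\geq0}\varphi^i(\theta)^{(-1)^i}.
\end{equation}
One may replace $\theta$ by any generator of the ideal $(\theta)$ with constant term $1$.
\end{lemma}

\begin{proof}
The ring $E_0\otimes B$ is a product of principal ideal domains. So $M[1/\varpi]=f\BV_B$ for some $f\in E_0\otimes\breve F[[x]]$ with $f(0)=1$. Then $M^\vee[1/\varpi]=\varphi(f)^{-1}\BV_B$, and $\theta=f\varphi(f)$ has the stated properties. A unit of $E_0\otimes B$ with constant term $1$ lies in the complete group $1+x(O_{E_0}\otimes\FS)$. Multiplying $\theta$ by it changes $f$ by an element of the same group.
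\end{proof}

\begin{proposition}\label{prop:dec}
There is a Schwartz function $\Phi$ with $\wh\Phi=-\Phi$ such that, for every sufficiently large finite extension $K/\breve F$ and every $u$ with $\fq(u)\in E_0^\times$,
\[
\Int(g,u)=\frac1{[K:\breve F]}\sum_{M\in\CN^g(O_K)}v_M(u)+\sum_{\gamma\in\Gamma}\Phi(\gamma u).
\]
\end{proposition}

\begin{proof}
Put $Z=\CN^g$. For $S\subseteq Z_{\rm red}$ irreducible and closed, $\Lambda(S)$ is a $g$-stable vertex lattice and $S\subseteq\CV(\Lambda(S))$. By Lem.~\ref{lem:fin}, $\Gamma$ therefore permutes the irreducible components of any $\Gamma$-stable closed subset of $Z_{\rm red}$ freely, with finitely many orbits. Let $A$ be the complete local ring of $Z$ at a closed point.

(a) \emph{$Z\otimes\BF$ is a scheme.} Let $M\in Z(\BF[[x]])$. In Lem.~\ref{lem:gen} we may take $\theta=1$, so $M$ contains a lattice $L\subset\BV$. Then $L\otimes\CE\to X$ is an isogeny over $\Spec\BF[[x]]$, and the framing is defined there. Hence $M$ factors through $\CN_{\rm red}$. An element of $A/\varpi$ that dies under all local $\BF$-homomorphisms to $\BF[[x]]$ is nilpotent. So the ideal of $\CN_{\rm red}$ is locally nilpotent on $Z\otimes\BF$.

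(b) \emph{$A[1/\varpi]$ is a finite product of fields.} Every maximal ideal of $A[1/\varpi]$ comes from a point of some $Z(O_K)$. A multiple of any tangent vector there is a deformation to $O_K[\epsilon]$ of $X$ with its $O_F[g]$-action. By (N3), this is an $O_F[g]$-linear map from the Hodge filtration to $\Lie X$. Such a map is zero, because $D(X)\otimes K$ is free of rank one over the product of fields $E\otimes_{F_0}K$. So all tangent spaces vanish, which proves (b).

By (b), the normalization of the maximal $\breve O$-flat closed formal subscheme of $Z$ is $\widetilde Z=\coprod_i\Spf O_{K_i}$, with finitely many components modulo $\Gamma$. If $K$ contains all conjugates of all $K_i$, then $\Int_{\CO_{\widetilde Z}}(u)$ is the first term of the asserted formula. Locally $Z$ is cut out in $\CN$ by $n-1$ equations, and by (b) they form a regular sequence after inverting $\varpi$. So a power of $\varpi$ kills the higher homology sheaves of $\CO_{\Gr(g)}\Lt\CO_\Delta$, and also the kernel and cokernel of $\CO_Z\to\CO_{\widetilde Z}$.

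It remains to write $\Int_\CG$ as $\sum_\gamma\Phi(\gamma\,\cdot)$ when $\CG$ is a $\Gamma$-equivariant coherent $\CO_Z$-module killed by a power of $\varpi$. We induct on the dimension of the support. By (a) and additivity, we may assume that $\CG$ is a sheaf on its reduced support. Let $S$ run through the irreducible components of the support. The kernel and cokernel of $\CG\to\bigoplus_S\CG|_S$ have support of smaller dimension. Now apply Prop.~\ref{prop:vert} to one $\CG|_S$ from each $\Gamma$-orbit. For a given $u$, all sums are finite by (N4).
\end{proof}

\subsection{The horizontal part}\label{ss:hor}
Let $k$ be inert. Write $\BV=\BV_k\oplus\BV^k$ and $u=u_k+u^k$, where $\BV_k$ is the summand belonging to $k$. Let $\underline\pi\in E_0^\times$ have component $\pi$ at $k$ and $1$ elsewhere. The \emph{nearby space} $V^{(k)}$ is the $E$-module $\BV$ with the form $\pair{\underline\pi^{-1}y,y'}$. Its invariant is $\fq'=\underline\pi^{-1}\fq$.

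On $\BV_k\smallsetminus0$, the valuations of $\fq$ and $\fq'$ have constant and opposite parities. Let $dy$ be the Haar measure on $\BV_k$ whose image under $\fq'$ is the restriction of the Haar measure of $k$ with $\vol(O_k)=1$. Put $e=d_k[K:\breve F]/[k:F_0]$ and $A_m=\{u\in\BV_k\mid\val_k\fq(u)\geq m\}$. For $u,y\in\BV_k$, define
\begin{equation}\label{eq:kappa}
\kappa(u,y)=\frac{e}{(1-q_k^{-1})\,|\fq(u)-\fq'(y)|_k}=e\sum_{m\in\BZ}q_k^m\,\one_{A_m}(u)\,\one_{A_{m+1}}(y).
\end{equation}
For a lattice $\Lambda\subset V^{(k)}$ and $u\in\BV$, define
\[
\bh_\Lambda(u)=\int_{\BV_k}\kappa(u_k,y)\,\one_\Lambda(y+u^k)\,dy.
\]
If $\Lambda^k$ is the projection of $\Lambda$ to $\BV^k$, then
\begin{equation}\label{eq:bound}
\bh_\Lambda(u)\leq C\,\one_{\Lambda^k}(u^k)\sum_m\min(1,q_k^m)\,\one_{A_m}(u_k),
\end{equation}
where $C$ depends only on the $\Gamma$-orbit of $\Lambda$. In particular, $\bh_\Lambda$ is locally integrable. The following is proved in \S\ref{s:CM}.

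\begin{theorem}\label{thm:CM}
Let $K$ be sufficiently large. Then $\CN^g(O_K)$ is in bijection with the set of triples $(k,\lambda,\Lambda)$, where $k$ is inert, $\lambda\colon k\to K$ is an $F_0$-embedding, and $\Lambda\subset V^{(k)}$ is a $g$-stable self-dual lattice. If $M$ corresponds to $(k,\lambda,\Lambda)$, then $\wh{v_M}$ is a non-negative function on $\BV$, and
\[
v_M+\wh{v_M}=\bh_\Lambda.
\]
\end{theorem}

\begin{proof}[Proof of Thm.~\ref{thm:geo}]
By Lem.~\ref{lem:fin} and \eqref{eq:bound}, both sums in Prop.~\ref{prop:dec} converge locally in $L^1$. So we may transform them term by term. The second sum contributes nothing to $\Int+\wh\Int$. For fixed $(k,\lambda)$ and $\zeta=\fq(u)$,
\[
\sum_\Lambda\bh_\Lambda(u)=\int_{\BV_k}\kappa(u_k,y)\,I\big(\fq'(y+u^k)\big)\,dy=e\int_{k^\times}I(\zeta+t)\,d^\times t,
\]
by the substitution $t=\fq'(y)-\fq(u_k)$. The values of $t$ that it misses are those with $\zeta+t\in\fq(\BV)$. For these, $I(\zeta+t)=0$, since $\BV$ has no self-dual lattice. For the same reason, the split factors contribute nothing to $\CT I(\zeta)$. Finally, there are $[k:F_0]$ embeddings $\lambda$, and $e\,[k:F_0]/[K:\breve F]=d_k$.
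\end{proof}

\section{Lengths at CM points}\label{s:CM}

We first parametrize the fixed points by lattices. We then attach a height to each of them, compute it, and take its Fourier transform.

\subsection{Fixed points and lattices}
Let $K$ contain all conjugates of the factors of $E_0$, and write $O_K=\FS/\xi$. For $M\in\CN^g(O_K)$, the algebra $E_0$ acts on $(E_0\otimes B)/\theta\cong K$ through an embedding $\lambda\colon k\to K$ of one factor. We call $\lambda$ the \emph{type} of $M$.

Fix $\lambda$ and put $d=d_k$. Then $k\otimes\breve F$ is a product of $d$ fields. Index them by $a\in\BZ/d$, so that $\sigma$ sends $a$ to $a+1$ and $\lambda$ extends to the field $\breve k$ of index $0$. Note that $[K:\breve k]=e$. Let $\xi_\lambda$ generate the kernel of $O_{\breve k}[[x]]\to O_K$, with $\xi_\lambda(0)=\pi$. Let $\theta\in E_0\otimes B$ be $\xi_\lambda/\pi$ in component $0$ and $1$ in all other components, and define $f$ by \eqref{eq:f}. The norm of $\theta$ to $B$ is $\xi$ up to a unit. By Lem.~\ref{lem:gen}, the fixed points of type $\lambda$ are those with $M[1/\varpi]=f\BV_B$.

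Let $\CO=\FS_{(\varpi)}$, a discrete valuation ring with residue field $\BF((x))$. Finite reflexive $\FS$-modules are free. So $M\mapsto M_\CO=M\otimes_\FS\CO$ is a bijection from the $\FS$-lattices with $M[1/\varpi]=f\BV_B$ to the $\CO$-lattices in $f\BV_\CO$. Its inverse is intersection with $f\BV_B$. For such $M$,
\begin{equation}\label{eq:sd}
M\in\CN(O_K)\iff M_\CO\text{ is self-dual for }\{\ ,\ \}.
\end{equation}
Indeed, $\xi$ is a unit of $\CO$, which gives one implication. Conversely, we have $M^\vee[1/\varpi]=\theta^{-1}f\BV_B$. So if $M_\CO$ is self-dual, then $M\subset M^\vee$ with determinant $\xi$. As $\xi(0)=\varpi$, the quotient is cyclic, hence isomorphic to $\FS/\xi$.

A self-dual $\CO$-lattice is $\tau$-stable by \eqref{eq:sym}. If $d$ is even, then $\tau^{d/2}$ preserves component $1$ of $f\BV_\CO$, and multiplies a generator by $\varphi(\xi_\lambda)/\pi$. This has negative valuation, so no lattice is $\tau$-stable. Thus split factors give no fixed points, and we assume from now on that $d$ is odd. Put $\varphi_k=\varphi^d$.

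\begin{lemma}\label{lem:w}
If $K$ is large enough, then for a suitable choice of $\xi_\lambda$ there is $w\in E_0\otimes\FS[1/x]$ such that $\omega=fw$ satisfies
\[
\omega\,\varphi(\omega)=\underline\pi^{-1}\delta,\qquad\delta\in1+\varpi^N(O_{E_0}\otimes\CO).
\]
It equals $1$ away from $k$, and its component $w_0$ is a unit of $O_{\breve k}[[x]]_{(\pi)}$.
\end{lemma}

\begin{proof}
Let $[\pi](T)=\pi T+T^{q_k^2}$, with iterates $[\pi^m]$. Choose $m$ with $\pi^{m+1}\in\varpi^NO_k$. Assume that $K$ contains a root of $[\pi^{m+1}]$ that is not a root of $[\pi^m]$, and lift it to $T\in xO_{\breve k}[[x]]$. Put
\[
\mu=[\pi^m](T),\qquad\xi_\lambda=[\pi](\mu)/\mu=\pi+\mu^{q_k^2-1}.
\]
This $\xi_\lambda$ vanishes in $K$ and has constant term $\pi$, so it generates the kernel. In particular, $\pi\nmid\mu$. We have $\varphi_k^2(T)\equiv[\pi](T)\bmod\pi$, and applying $[\pi]$ improves such a congruence by one power of $\pi$. Hence
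\[
\varphi_k^2(\mu)\equiv\xi_\lambda\,\mu\mod\varpi^N.
\]
Choose $w_0,w_0'\in O_{\breve k}((x))$ that are congruent modulo $\varpi^N$ to $\mu/\varphi_k(\mu)$ and to its inverse. Then $\xi_\lambda w_0\varphi_k(w_0)\equiv1$. For $0\leq a<d$, take $w_a=\varphi^a(w_0)$ if $a$ is even, and $w_a=\pi^{-1}\varphi^a(w_0')$ if $a$ is odd.
\end{proof}

\begin{lemma}\label{lem:desc}
Let $A$ be $\CO$ or $\breve O$. Every $\tau$-stable $A$-lattice $L\subset\BV_A$ equals $\Lambda_A$, where $\Lambda=L\cap\BV$.
\end{lemma}

\begin{proof}
Otherwise $(L\cap\varpi^{-1}\Lambda_A)/\Lambda_A$ is a non-zero $\tau$-stable subspace of $(\varpi^{-1}\Lambda/\Lambda)\otimes A$. Its reduced echelon basis is fixed by $\tau$, so it lies in $\varpi^{-1}\Lambda/\Lambda$. This contradicts the definition of $\Lambda$.
\end{proof}

Write $M_\CO=\omega L$. We have $\{\omega y,\omega y'\}=\{\underline\pi^{-1}\delta y,y'\}$, and $\delta$ is a unit of $O_F[g]\otimes_{O_F}\CO$. So for $g$-stable $L$, the lattice $M_\CO$ is self-dual if and only if $L$ is self-dual for $\{\underline\pi^{-1}y,y'\}$. Such an $L$ is $\tau$-stable. By \eqref{eq:sd} and Lem.~\ref{lem:desc}, the map
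\[
\Lambda\longmapsto M=\omega\Lambda_\CO\cap f\BV_B
\]
is a bijection from the $g$-stable self-dual lattices in $V^{(k)}$ to the fixed points of type $\lambda$. This is the first claim of Thm.~\ref{thm:CM}.

\subsection{A canonical height}
Fix corresponding $\Lambda$ and $M$, and put $\Lambda_0=\varpi^NO_E\Lambda\subseteq\Lambda$. For any lattice $L$ with $\Lambda_0\subseteq L\subseteq\Lambda$ and any $j\geq0$, define the $\FS$-lattice
\[
M_j(L)=\omega L_\CO\cap f_j\BV_B,\qquad f_j=f\prod_{0\leq i<j}\tau^i(\theta)^{-1}.
\]
Then $M_0(\Lambda)=M$ and $M_1(\Lambda)=M^\vee$. We have
\[
f_j=\tau^j(\theta)f_{j+1},\qquad\tau(f_j)=\varphi(\theta)f_{j+1},\qquad\tau(\omega)=\omega\,\varphi(\delta)/\delta.
\]
Since $(1-\varphi(\delta)/\delta)\Lambda_\CO\subseteq(\Lambda_0)_\CO$, these relations give the following properties.
\begin{enumerate}
\item[(M1)] $M_j(L)\subset M_{j+1}(L)$. The quotient is isomorphic to $\FS/\tau^j(\xi)$, a discrete valuation ring with uniformizer $x$.
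\item[(M2)] $\tau$ maps $M_j(L)$ into $M_{j+1}(L)$, with determinant $\varphi(\xi)$ up to a unit.
\item[(M3)] For $y\in\Lambda$, we have $\omega y\in M_j(L)[1/x]$ if and only if $y\in L$.
\item[(M4)] Every $z\in\BV+\omega\Lambda$ satisfies $z-\tau z\in M_{j+1}(L)[1/x]$.
\end{enumerate}

\begin{lemma}\label{lem:tel}
Put $M_j=M_j(\Lambda)$ and $L_j=\BV\cap\ov M_j$. There are $h_j\in[0,\infty]$ such that, as functions on $\BV$,
\[
\lim_{j\to\infty}q^{-2j}v_{M_j}=v_M+\sum_{j\geq1}q^{-2j}h_j\one_{L_j}.
\]
If $h_j\ne0$, then $L_j^\vee\subseteq L_j$.
\end{lemma}

\begin{proof}
Let $b\in M_j$ generate $M_j/M_{j-1}$, and let $h_j$ be the order of $\tau b$ in $M_{j+1}/M_j$. For the formula, it suffices to show that
\[
v_{M_j}(u)=q^2v_{M_{j-1}}(u)+h_j\one_{L_j}(u).
\]
We argue as for \eqref{eq:rec}. If $u\notin L_j$, all terms vanish. Otherwise $t=v_{M_j}(u)$ is positive. Write $u=y+r$ with $y\in M_j$ and $r\in x^t\BV[[x]]$, and let $s$ be the order of $y$ in $M_j/M_{j-1}$. From $u=\tau y+\tau r$ and \eqref{eq:ord}, we get $t=q^2s+h_j$. So $s<t$ or $r=0$, and $v_{M_{j-1}}(u)=s$.

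If $h_j\ne0$, then $\ov M_j$ is $\tau$-stable, hence spanned by $L_j$ by Lem.~\ref{lem:desc}. As $\ov M\subseteq\ov M_j$, the dual of $\ov M_j$ lies in $\ov{M^\vee}=\ov M_1\subseteq\ov M_j$.
\end{proof}

\subsection{Isogenies}
Write $v^+=\max(v,0)$.

\begin{lemma}\label{lem:isog}
Let $\Lambda_0\subseteq L\subset L'\subseteq\Lambda$ with $\len(L'/L)=1$, and let $z\in\BV+\omega\Lambda$. Then
\[
v^+_{M_j(L')}(z)=\sum_{y\in L'/L}v^+_{M_j(L)}(z+\omega y)+O(1),
\]
with an error bounded independently of $j$.
\end{lemma}

\begin{proof}
In this proof, write $P,P'$ for $M_j(L),M_j(L')$, and $Q,Q'$ for $M_{j+1}(L),M_{j+1}(L')$. The modules $P'/P$ and $Q'/Q$ are finitely generated and embed in $L'_\CO/L_\CO\cong\BF((x))$. So they are free of rank one over $\BF[[x]]$, say with generators $b$ and $b'$. In $Q'/Q$, write $b=a_1b'$ and $\tau b=a_2b'$. By (M2), $a_2$ divides $\varphi(\xi)$ modulo $\varpi$. So $\ord a_2\leq q[K:\breve F]$, independently of $j$.

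Put $t=v_{P'}(z)$. By (M3), $v_P(z+\omega y)\leq t$ for all $y\in L'$, so we may assume $t>0$. Choose $r\in x^t\BV[[x]]$ congruent to $z$ modulo $P'[1/x]$. Then
\[
z+\omega y\equiv r+T_yb\mod P[1/x],
\]
with $q^2$ distinct elements $T_y\in\BF((x))$, and
\[
v_P(z+\omega y)=\min(t,\ord T_y).
\]
By (M4), $r-\tau r\equiv a_0b'$ modulo $Q[1/x]$ for some $a_0\in\BF((x))$, and the $T_y$ are the roots of
\[
a_0+a_1T-a_2T^{q^2}.
\]
By \eqref{eq:ord}, $\ord a_0=v_Q(r-\tau r)\geq t$. If $t=\infty$, then $0$ is a root, and both sides of the asserted formula are infinite. Assume $t<\infty$.

Suppose that $a_1$ is a unit. Then exactly one root has positive order, and this order is at least $t$. So the sum equals $t$.

Suppose that $a_1$ is not a unit. Then $\ov P{}'\subseteq\ov Q$. Both contain $\ov P$ with colength one, so they are equal. The coefficient of $x^t$ in $r$ is not in $\ov P{}'=\ov Q$, so $\ord a_0=t$. Hence all roots have order less than $t$. By Gauss' lemma, the sum equals
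\[
\sum_y\max(0,\ord T_y)=t-\min(t,\ord a_1,\ord a_2).\qedhere
\]
\end{proof}

\subsection{The maximal order}

\begin{lemma}\label{lem:max}
Let $u\in\BV$ with $u_k\ne0$, and let $y\in\Lambda$. Then
\[
\lim_{l\to\infty}q_k^{-2l}\,v^+_{M_{dl}(\Lambda_0)}(u+\omega y)=\int_{\BV_k}\kappa(u_k,y')\,\one_{\Lambda_0}(y'+u^k+y)\,dy'.
\]
\end{lemma}

\begin{proof}
Since $\Lambda_0$ is $O_E$-stable, $M_{dl}(\Lambda_0)$ decomposes along the components of $E_0\otimes\breve F$. The value of $v$ at $z=u+\omega y$ is the minimum of its values on the components. Away from $k$ we have $f_j=\omega=1$. There $v$ is $\infty$ if $u^k+y^k\in\Lambda_0$, and $0$ otherwise. So we may assume $u^k+y^k\in\Lambda_0$, and consider only the components $z_a$ for $a\in\BZ/d$. The lattices $M_{dl}(\Lambda_0)$ and $M_{dl+1}(\Lambda_0)$ differ only in component $0$. By (M2) and (M4), $v(z_{a+2})\geq q^2v(z_a)$ whenever $a+2\ne0$. As $d$ is odd, it follows that $v^+(z)=v^+(z_0)$.

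Let $b$ generate $\Lambda_0\cap\BV_k$ over $O_E$. Write $u_k=\alpha b$ and $y_k=\beta b$, where $\alpha,\beta\in k\otimes F$ have valuations $r$ and $s$. Put $\theta_i=\varphi_k^i(\xi_\lambda)/\pi$. Component $0$ of $M_{dl}(\Lambda_0)$ is generated over $O_{\breve k}[[x]]$ by $\pi^{-l}f_{dl}b$. The coordinate of $z_0$ is therefore $\Sigma_1+\Sigma_2$, where
\[
\Sigma_1=\alpha\pi^l\prod_{i\geq0}\theta_{2i+1}\prod_{i\geq l}\theta_{2i}^{-1},\qquad\Sigma_2=\beta\pi^lw_0\prod_{0\leq i<l}\theta_{2i}.
\]
Up to a unit of $O_{\breve k}[[x]]$, the series $\theta_i$ has the form $1+(\text{unit})\,x^{eq_k^i}/\pi$. Expand the products, for $l$ large. A non-integral term of $\Sigma_1$ needs at least $r+l+1$ factors $\pi^{-1}$. There is a unique such term of least degree. Its degree is $e$ times the sum of the first $r+l+1$ entries of
\[
q_k,\ q_k^3,\ \dots,\ q_k^{2l-1},\ q_k^{2l},\ q_k^{2l},\ q_k^{2l},\ \dots.
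\]
Hence
\[
\ell_1:=\lim_l q_k^{-2l}v(\Sigma_1)=\begin{cases}e\,q_k^{2r+3}/(q_k^2-1),&r\leq-1,\\ e\,\big(r+1+q_k/(q_k^2-1)\big),&r\geq-1.\end{cases}
\]
If $s\geq0$, then $v(\Sigma_2)=\infty$, and we put $\ell_2=\infty$. Let $s<0$. Since $\varpi^N\beta$ is integral and $w_0$ is invertible modulo $\varpi^N$, the factor $w_0$ changes $v(\Sigma_2)$ by a bounded amount. The same expansion gives $v(\Sigma_2)=e(1+q_k^2+\dots+q_k^{2(s+l)})+O(1)$, so
\[
\ell_2:=\lim_l q_k^{-2l}v(\Sigma_2)=e\,q_k^{2s+2}/(q_k^2-1).
\]
In all cases $\ell_1\ne\ell_2$. So the limit in the lemma is $\min(\ell_1,\ell_2)$.

On the other side, $O_Eb$ has measure $|\fq'(b)|_k/(1+q_k^{-1})$. If $\beta'$ has valuation $s'$, then \eqref{eq:kappa} gives
\[
\vol(O_Eb,dy)\,\kappa(\alpha b,\beta'b)=\frac e{q_k^2-1}\min\big(q_k^{2r+3},q_k^{2s'+2}\big).
\]
If $s<0$, then $s'=s$ on the whole domain of integration, and the integral is $\min(\ell_1,\ell_2)$. If $s\geq0$, we sum over $s'\geq0$ with weights $(1-q_k^{-2})q_k^{-2s'}$, and obtain $\ell_1$.
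\end{proof}

\subsection{Proof of Thm.~\ref{thm:CM}}
Apply Lem.~\ref{lem:isog} along a composition series of $\Lambda/\Lambda_0$. This gives
\[
v_{M_j(\Lambda)}(u)=\sum_{y\in\Lambda/\Lambda_0}v^+_{M_j(\Lambda_0)}(u+\omega y)+O(1).
\]
Divide by $q^{2j}$ and let $j=dl\to\infty$. By Lems.~\ref{lem:tel} and \ref{lem:max}, for $u_k\neq0$,
\begin{equation}\label{eq:h}
\bh_\Lambda(u)=v_M(u)+\sum_{j\geq1}q^{-2j}h_j\one_{L_j}(u).
\end{equation}
In particular, all $h_j$ are finite.

Next we show that $\wh{\bh_\Lambda}=\bh_\Lambda$. Consider the lattices $B_m=A_m\oplus A_{m+1}$ in the orthogonal sum $(\BV_k,\fq)\oplus(\BV_k,\fq')$. Thus $B_m$ is defined by the condition that $\fq$ and $\fq'$ both have valuation $\geq m$. If $\pi^\nu$ generates the different of $k/F_0$, then $B_m^\vee=B_{m'}$ with $m'=-m-1-2\nu$. Since $[B_m:B_{m+1}]=q_k^2$, the self-dual volume of $B_m$ is $q_k^{m'-m}$. By \eqref{eq:kappa},
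\[
\bh_\Lambda=e\sum_mq_k^m\Psi_m,\qquad\Psi_m(u)=\int_{\BV_k}\one_{B_m}(u_k,y)\,\one_\Lambda(y+u^k)\,dy.
\]
As $\Lambda$ is self-dual in $V^{(k)}$, Plancherel's formula in $y$ gives $\wh{\Psi_m}=q_k^{m'-m}\Psi_{m'}$. So the Fourier transform permutes the terms of the sum.

Finally, $v_M=\sum_{t\geq1}\one_{\{v_M\geq t\}}$. The sets $\{u\in\BV\mid v_M(u)\geq t\}$ are nested lattices inside the integral lattice $L_0$. So \eqref{eq:h} expresses $\bh_\Lambda$ as $\sum_Lc_L\one_L$, where $c_L\geq0$ and the lattices with $c_L>0$ form a chain. Such an expression is unique, because these lattices are the superlevel sets of the function. The Fourier transform $\sum_Lc_L\vol(L)\one_{L^\vee}$ is another such expression. Hence
\[
c_{L^\vee}=\vol(L)\,c_L\quad\text{for all }L.
\]
The space $\BV$ has no self-dual lattice. So the lattices occurring in $v_M$ have volume $<1$, and by Lem.~\ref{lem:tel} the remaining ones have volume $>1$. The Fourier transform exchanges the two parts, and $\wh{v_M}=\bh_\Lambda-v_M\geq0$. \qed

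\part{Application to the AFL}

\section{Orbital integrals}

\subsection{Lattice counting}\label{ss:count}
For regular semisimple $(\gamma,u')=(\gamma,u_1,u_2)\in(S_n\times V_n')(F_0)$, put
\[
\Orb(\gamma,u',s)=\int_{\mathrm{GL}_n(F_0)}\one_{(S_n\times V'_n)(O_{F_0})}(h^{-1}\gamma h,h^{-1}u_1,u_2h)\,(-q^{-s})^{\val\det h}\,dh,
\]
where $\mathrm{GL}_n(O_{F_0})$ has volume $1$. The transfer factor is $(-1)^m$, with $m=\val\det(\gamma^iu_1)_{0\leq i<n}$. By definition, $\del(\gamma,u')$ is the derivative of $(-1)^m\Orb(\gamma,u',s)$ at $s=0$. The element $(\gamma,u')$ \emph{matches} $(g,u)\in\mathrm U(V)\times V$ if some $F$-linear isomorphism $F^n\to V$ takes $(\gamma,u_1,u_2)$ to $(g,u,\pair{\cdot,u})$.

Let $(g,u)$ be regular semisimple. Let $c$ be the conjugate-linear involution of $V$ with $c(g^iu)=g^{-i}u$ for all $i$. It is anti-unitary, and it is characterized by $cu=u$ and $cgc=g^{-1}$. Put
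\[
\CA(g,u)=\{\text{lattices }\Lambda\subset V\mid g\Lambda=\Lambda,\ u\in\Lambda\cap\Lambda^\vee\}.
\]
If this set is non-empty, its least element is $L=\sum_{0\leq i<n}O_Fg^iu$ and its greatest is $L^\vee$. The number of its self-dual elements is $I(g,u)$. Define
\[
J(g,u;X)=\sum_{\Lambda\in\CA(g,u),\ c\Lambda=\Lambda}(-X)^{\len(\Lambda/L)},\qquad J_0=J|_{X=1},\qquad J_1=-\frac{dJ}{dX}\Big|_{X=1}.
\]
In the basis $g^iu$, the matrices of $g$, of $c$ and of the form vary continuously. So $I$ and $J$ are locally constant in $(g,u)$.

Under a matching, $c$ corresponds to conjugation on $F^n$. The $c$-stable lattices are the $hO_F^n$ with $h\in\mathrm{GL}_n(F_0)$, and $\len(hO_F^n/L)=m-\val\det h$. As in \cite{RTZ}, we get
\begin{equation}\label{eq:orb}
(-1)^m\Orb(\gamma,u',s)=q^{-ms}J(g,u;q^s).
\end{equation}

\subsection{The functional equation}
Let $V$ and $g$ be as in \S\ref{ss:setup}. Like $I$, the functions $J$, $J_0$ and $J_1$ become functions of $\zeta\in E_0^\times$. Let $\CF$ be the Fourier transform on $E_0$ with kernel $\psi(\tr_{E_0/F_0}a\zeta)$ and self-dual measure. Put $\nu(a)=\val\mathrm{Nm}_{E_0/F_0}(a)=\sum_kd_k\val_k(a_k)$. Define an operator $\CH$ on $L^2(E_0)$ by
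\[
\CF(\CH h)(a)=(-q)^{\nu(a)}\,\CF h(-1/a).
\]
The substitution $a\mapsto1/a$ has Jacobian $q^{2\nu(a)}$. So $\CH$ is unitary, and $\int h\,\CH h'=\int h'\,\CH h$.

\begin{lemma}\label{lem:hankel}
For $h\in L^2(E_0)$, the function $h\circ\fq$ is locally integrable on $V$, and its Fourier transform is $\varepsilon_V(\CH h)\circ\fq$.
\end{lemma}

\begin{proof}
For a Schwartz function $\Phi$ on $V$, the measure $\fq_*\Phi$ has Fourier transform $G_\Phi(a)=\int_V\Phi(u)\psi(\pair{au,u})\,du$. For $a\in E_0^\times$, the Gauss integral of $\psi(\pair{au,u})$ over a large lattice is $\varepsilon_V(-q)^{\nu(a)}$, as one sees by diagonalizing the form. Completing the square gives Weil's formula \cite{We},
\[
G_{\wh\Phi}(a)=\varepsilon_V(-q)^{\nu(a)}G_\Phi(-1/a).
\]
Applied factor by factor, it shows that $G_\Phi(a)=O\big(\prod_k\min(1,|a_k|_k^{-1})\big)$. So $\fq_*\Phi\in L^2(E_0)$, which gives the local integrability. The formula now reads $\fq_*\wh\Phi=\varepsilon_V\CH(\fq_*\Phi)$. Pair it with $h$.
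\end{proof}

\begin{proposition}\label{prop:an}
The functions $J_0$ and $J_1$ lie in $L^2(E_0)$, and the following hold.
\begin{enumerate}
\item On $V$, we have $\wh{J_0\circ\fq}=\varepsilon_V\,J_0\circ\fq$.
\item Suppose that $V=\BV$, and that $J_0$ vanishes on the open set $\Omega=\fq(\BV)\cap E_0^\times$. Then
\[
J_1\circ\fq+\wh{J_1\circ\fq}=(\CT J_0)\circ\fq.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
In the model $(E,g,1)$, the involution $c$ is the conjugation of $E/E_0$. The lattices stable under $g$ and $c$ are the $\fa\otimes O_F$, where $\fa\subset E_0$ is an $O_{F_0}$-lattice stable under the order $\mathfrak o=O_F[g]\cap E_0$. Let $\fa^*$ be the trace dual and $\ell(\fa)=\len(\fa/\mathfrak o)$. Then
\[
J(\zeta;X)=\sum_{\fa\ni1}(-X)^{\ell(\fa)}\one_{\fa^*}(\zeta),\qquad\CF J(a;X)=\vol(\mathfrak o^*)\sum_{\fa\ni1,\,a}(-X/q)^{\ell(\fa)}.
\]
Since $\varpi^NO_{E_0}\fa\subseteq\fa\subseteq O_{E_0}\fa$, the number of terms with given $\ell(\fa)$ grows polynomially. So the first series converges in $L^1\cap L^2$ for $|X|<q^{1/2}$. Substituting $\fa=a\fa'$ in the second gives
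\[
\CF J(a;X)=X^{-\nu(a)}(-q)^{\nu(a)}\,\CF J(-1/a;X).
\]
At $X=1$ this says $\CH J_0=J_0$, and Lem.~\ref{lem:hankel} gives (1). The derivative at $X=1$ is
\[
\CF(J_1-\CH J_1)=\nu\cdot\CF J_0.
\]

For (2), by Lem.~\ref{lem:hankel} it remains to show that $J_1-\CH J_1=\CT J_0$ on $\Omega$. Let $h$ be a Schwartz function supported in $\Omega$, and define $h'\in L^2$ by $\CF h'=\nu\cdot\CF h$. On the support of $\CF h$ we have $\val_k=m_0+\sum_{m>m_0}\one_{\pi^mO_k}$, for all sufficiently negative $m_0$. Multiplying $\CF h$ by $\one_{\pi^mO_k}(a_k)$ averages $h$ over translations by the dual fractional ideal of $k$. The Haar probability measures of all fractional ideals of $k$ add up to $d^\times t$. So $h'=\CT h$ outside $\Omega$. As $J_0$ vanishes on $\Omega$,
\[
\int(J_1-\CH J_1)\,h=\int J_0\,h'=\int J_0\,\CT h=\int(\CT J_0)\,h.
\]
In the last step, $t$ ranges over a compact subset of $k^\times$, so Fubini's theorem applies.
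\end{proof}

\section{Proof of the AFL}

\subsection{Vectors of unit norm}\label{ss:ind}
The following reduction is due to Z.~Zhang \cite{ZZ}. Earlier versions, which need $q$ to be large, are in \cite{M-Th,Z19}.

\begin{lemma}\label{lem:ind}
Let $(g,u)$ be regular semisimple on a space $V$ of dimension $n\geq2$. Assume that $\pair{u,u}=1$, and that $a=1-\pair{gu,u}$ is a unit. Then there is a regular semisimple pair $(g^\flat,u^\flat)$ on $u^\perp$ with the same $I$ and the same $J$. If $V=\BV$, it also has the same $\Int$.
\end{lemma}

\begin{proof}
Put $w=gu-u$, so that $\pair{w,u}=-a$ and $\pair{w,w}=a+\ov a$. The map
\[
r(y)=y-\ov a^{-1}\pair{y,w}\,w
\]
is unitary, has inverse $y\mapsto y-a^{-1}\pair{y,w}w$, and sends $u$ to $gu$. So $g^\flat=r^{-1}g$ fixes $u$. Put $u^\flat=u+a^{-1}w\in u^\perp$.

A subspace containing $u$ and $w$ is $r$-stable. So it is $g$-stable if and only if it is $g^\flat$-stable, and $(g^\flat,u^\flat)$ is regular semisimple. Likewise, a lattice $\Lambda$ with $u,w\in\Lambda\cap\Lambda^\vee$ is $r$-stable. Hence $\Lambda^\flat\mapsto\Lambda^\flat\oplus O_Fu$ is a bijection $\CA(g^\flat,u^\flat)\to\CA(g,u)$. It respects inclusions, lengths and duals.

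The anti-unitary involution $gc$ sends $w$ to $-w$, so it conjugates $r$ to $r^{-1}$. Therefore $g^\flat c=r^{-1}gc$ is an involution, and so it conjugates $g^\flat$ to its inverse. It fixes $u$. It also fixes $a^{-1}w$, because $r^{-1}w=-(\ov a/a)w$. So on $u^\perp$ it is the involution attached to $(g^\flat,u^\flat)$. This proves the claims about $I$ and $J$.

Let $V=\BV$, and identify $\CN^\flat=\CZ(u)$ with $\CN_{n-1}$. Then $S=\CZ(u)\cap\CZ(gu)$ is the KR divisor of $u^\flat$ on $\CN^\flat$. Parametrize $\Gr(g)$ by $z\mapsto(g^{-1}z,z)$. It meets $\CN^\flat\times\CN^\flat$ in $S$, which has codimension two, so this intersection is Tor-independent. On $S$, the vector $w$ is a homomorphism. So $r=1-\ov a^{-1}ww^*$ is an automorphism of $X$ there, and $r$ acts trivially on $S$. Hence $g^{-1}$ and $(g^\flat)^{-1}$ agree on $S$, and
\[
\CO_{\Gr(g)}\Lt_{\CO_{\CN\times\CN}}\CO_{\CN^\flat\times\CN^\flat}=\CO_{\Gr(g^\flat)}\Lt_{\CO_{\CN^\flat\times\CN^\flat}}\mathrm{pr}_2^*\CO_S.
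\]
Take the derived restriction to the diagonal of $\CN^\flat$. The Euler characteristics of the two sides are $\Int(g,u)$ and $\Int(g^\flat,u^\flat)$.
\end{proof}

\subsection{The uncertainty principle}
We use the argument of \cite{BP} and \cite{LZ}, applied to distributions.

\begin{lemma}\label{lem:unc}
Let $D$ be a locally integrable function on $V\neq0$ that vanishes outside $\{u\mid\pair{u,u}\in\varpi O_{F_0}\}$. If $\wh D=\varepsilon_VD$, then $D=0$.
\end{lemma}

\begin{proof}
Consider the Weil representation of $\mathrm{SL}_2(F_0)$ on distributions on $V$ \cite{We}. The matrix $n(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ acts by multiplication by $\psi(b\pair{u,u})$, and the Weyl element acts by $\varepsilon_V$ times the Fourier transform. So $D$ is fixed by the Weyl element and by $n(\varpi^{-1}O_{F_0})$. The group they generate contains $\operatorname{diag}(\varpi,\varpi^{-1})$, hence every $n(b)$. Thus $D$ is supported on the null set $\{\pair{u,u}=0\}$.
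\end{proof}

\subsection{Comparison}

\begin{theorem}\label{thm:final}
Let $(g,u)$ be regular semisimple on a hermitian space $V$ of dimension $n\geq1$. Then $J_0(g,u)=I(g,u)$. If $V=\BV$, then moreover $J_1(g,u)=\Int(g,u)$.
\end{theorem}

\begin{proof}
We induct on $n$. All four numbers vanish unless $\pair{u,u}$, $\pair{gu,u}$ and the characteristic polynomial of $g$ are integral. Suppose that they are, and that $\pair{u,u}$ is a unit. If $n=1$, then $\varepsilon_V=1$ and $\CA(g,u)=\{O_Fu\}$, so $J_0=I=1$. Let $n\geq2$. None of the four numbers changes when $u$ is scaled by a unit or $g$ is replaced by $-g$. As $p$ is odd, we can thus arrange the hypotheses of Lem.~\ref{lem:ind}, and apply the induction hypothesis. So the theorem holds whenever $\pair{u,u}\notin\varpi O_{F_0}$.

All four numbers are locally constant in $(g,u)$, by \S\ref{ss:count} and (N4). Elements with separable characteristic polynomial are dense in $\mathrm U(V)$. It therefore suffices to fix $g$ as in \S\ref{ss:setup}, and to prove each identity for almost all $u$.

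The function $I\circ\fq$ is the sum of $\one_\Lambda$ over the $g$-stable self-dual lattices in $V$. It is locally integrable by Lem.~\ref{lem:fin}, equals its Fourier transform, and is zero if $\varepsilon_V=-1$. By Prop.~\ref{prop:an}\,(1), Lem.~\ref{lem:unc} applies to $(J_0-I)\circ\fq$. Hence $J_0=I$ for all $V$ of dimension $n$. This is the Jacquet--Rallis fundamental lemma.

In particular, $J_0$ vanishes on $\BV$. Put $D=J_1\circ\fq-\Int(g,\cdot)$. By Prop.~\ref{prop:an}\,(2) and Thm.~\ref{thm:geo},
\[
D+\wh D=(\CT J_0-\CT I)\circ\fq=0.
\]
By Lem.~\ref{lem:unc}, $D=0$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:AFL}]
On $\BV$ we have $J_0(g,u)=I(g,u)=0$. Differentiating \eqref{eq:orb} at $s=0$ gives
\[
\del(\gamma,u')=-J_1(g,u)\log q=-\Int(g,u)\log q.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACZ} T. Ahsendorf, C. Cheng, and Th. Zink, \textit{$\mathcal O$-displays and $\pi$-divisible formal $\mathcal O$-modules}, J. Algebra \textbf{457} (2016), 129--193.

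\bibitem{BP} R. Beuzart-Plessis, \textit{A new proof of the Jacquet--Rallis fundamental lemma}, Duke Math. J. \textbf{170} (2021), 2805--2814.

\bibitem{Ch} C. Cheng, \textit{Breuil $\mathcal O$-windows and $\pi$-divisible $\mathcal O$-modules}, Trans. Amer. Math. Soc. \textbf{370} (2018), 695--726.

\bibitem{Gr} B. Gross, \textit{On canonical and quasi-canonical liftings}, Invent. Math. \textbf{84} (1986), 321--326.

\bibitem{Ho} B. Howard, \textit{Linear invariance of intersections on unitary Rapoport--Zink spaces}, Forum Math. \textbf{31} (2019), 1265--1281.

\bibitem{KR} S. Kudla and M. Rapoport, \textit{Special cycles on unitary Shimura varieties I. Unramified local theory}, Invent. Math. \textbf{184} (2011), 629--682.

\bibitem{Lau} E. Lau, \textit{Frames and finite group schemes over complete regular local rings}, Doc. Math. \textbf{15} (2010), 545--569.

\bibitem{LZ} C. Li and W. Zhang, \textit{Kudla--Rapoport cycles and derivatives of local densities}, J. Amer. Math. Soc. \textbf{35} (2022), 705--797.

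\bibitem{Li} Q. Li, \textit{An intersection formula for CM cycles on Lubin--Tate spaces}, Duke Math. J. \textbf{171} (2022).

\bibitem{Lub} J. Lubin, \textit{Finite subgroups and isogenies of one-parameter formal Lie groups}, Ann. of Math. (2) \textbf{85} (1967), 296--302.

\bibitem{M-Th} A. Mihatsch, \textit{Relative unitary RZ-spaces and the arithmetic fundamental lemma}, J. Inst. Math. Jussieu \textbf{21} (2022), 241--301.

\bibitem{M-LC} A. Mihatsch, \textit{Local constancy of intersection numbers}, Algebra Number Theory \textbf{16} (2022), 505--519; numbering as in arXiv:2004.12172.

\bibitem{MZ} A. Mihatsch and W. Zhang, \textit{On the Arithmetic Fundamental Lemma conjecture over a general $p$-adic field}, arXiv:2104.02779.

\bibitem{RTZ} M. Rapoport, U. Terstiege, and W. Zhang, \textit{On the arithmetic fundamental lemma in the minuscule case}, Compos. Math. \textbf{149} (2013), 1631--1666.

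\bibitem{Vo} I. Vollaard, \textit{The supersingular locus of the Shimura variety for $\mathrm{GU}(1,s)$}, Canad. J. Math. \textbf{62} (2010), 668--720.

\bibitem{VW} I. Vollaard and T. Wedhorn, \textit{The supersingular locus of the Shimura variety of $\mathrm{GU}(1,n-1)$ II}, Invent. Math. \textbf{184} (2011), 591--627.

\bibitem{We} A. Weil, \textit{Sur certains groupes d'op\'erateurs unitaires}, Acta Math. \textbf{111} (1964), 143--211.

\bibitem{Z12} W. Zhang, \textit{On arithmetic fundamental lemmas}, Invent. Math. \textbf{188} (2012), 197--252.

\bibitem{Z14} W. Zhang, \textit{Fourier transform and the global Gan--Gross--Prasad conjecture for unitary groups}, Ann. of Math. (2) \textbf{180} (2014), 971--1049.

\bibitem{Z19} W. Zhang, \textit{Weil representation and Arithmetic Fundamental Lemma}, Ann. of Math. (2) \textbf{193} (2021), 863--978.

\bibitem{ZZ} Z. Zhang, \textit{Maximal parahoric arithmetic transfers, resolutions and modularity}, arXiv:2112.11994.

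\end{thebibliography}
\end{document}
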